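\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}\newcommand{\cI}{\mathcal I}\newcommand{\cT}{\mathcal T}
\newcommand{\sG}{\mathsf G}\newcommand{\eps}{\varepsilon}
\newcommand{\wti}{\widetilde}\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\new}{\mathrm{new}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Almost Periodicity in Time Is Not a Spectral Property]{Almost Periodicity in Time Is Not a Spectral Property of CMV, Jacobi, and Schr\"odinger Operators}
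\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the defocusing Ablowitz--Ladik lattice, the Toda lattice, and the KdV equation, we construct pairs of almost periodic initial data whose Lax operators are unitarily equivalent, reflectionless, and have the same density of states, although one solution is almost periodic in space and time and the other is not almost periodic in time. These spectral data therefore cannot decide for which initial data Deift's conjecture holds. The frequencies may be confined to arbitrary dense groups. In contrast, every time-periodic solution of the Ablowitz--Ladik lattice has finite-gap spectrum.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper asks how much the spectral data of a Lax operator reveal about the recurrence of the associated nonlinear flow. Our first example is the full-lattice CMV operator $U$ with Verblunsky coefficients $\{\alpha_k\}_{k\in\Z}\subset\D$, for which we use the Weyl--Titchmarsh theory and the conventions of Gesztesy and Zinchenko \cite{GZ06}. It is the Lax operator of the defocusing Ablowitz--Ladik lattice
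\begin{equation}\label{AL}
\dot\alpha_k=i\rho_k^2(\alpha_{k+1}+\alpha_{k-1}),\qquad \rho_k^2=1-|\alpha_k|^2 .
\end{equation}
The other two examples are the Toda lattice and the KdV equation,
\begin{gather}
\dot a_n=\tfrac12a_n(b_{n+1}-b_n),\qquad \dot b_n=a_n^2-a_{n-1}^2,\qquad a_n>0,\label{Toda}\\
u_t=6uu_x-u_{xxx},\label{KdV}
\end{gather}
with Lax operators $(J\psi)_n=a_n\psi_{n+1}+b_n\psi_n+a_{n-1}\psi_{n-1}$ and $-d^2/dx^2+u$, respectively. In each case a bounded solution is determined by its initial data (for \eqref{KdV}, see \cite{CKV24}).

Smooth periodic data for \eqref{KdV} evolve almost periodically in time \cite{MT76}. Deift \cite{De08} conjectured that the same is true of almost periodic data. This has been confirmed for several classes of data, for instance in \cite{BDGL18}, \cite{Eg94}, \cite{EVY19} for KdV, in \cite{BDLV18}, \cite{LYZZ17} for Toda, and in \cite{FLLZ25} for the nonlinear Schr\"odinger equation. The method, which goes back to Sodin and Yuditskii \cite{SY95}, \cite{SY97}, imposes conditions on the spectrum and then treats all reflectionless operators with that spectrum at once.

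The conjecture is false in general. Chapouto, Killip, and Vi\c{s}an \cite{CKV24} found a KdV solution which loses almost periodicity in space, and Zhang \cite{Zh26} obtained smooth limit-periodic counterexamples by a category argument. Damanik, Luki\'c, Volberg, and Yuditskii \cite{DLVY21} proposed a program for a reflectionless counterexample, based on the dichotomy of \cite{VY14}. There, too, the failure would be a property of the spectrum.

It remains to describe the data for which the conjecture holds, and this body of work suggests that the answer should be spectral. We show that it is not.

The construction approximates by finite-gap solutions, opening a large number of small gaps at each step. For most values of the new phases their effects cancel, as in the random trigonometric series of Salem and Zygmund \cite{SZ54}. For exceptional values they add up. The cancellation is so likely that the new time frequencies can be adjusted to steer one orbit into the exceptional set while another avoids it forever. The idea of keeping the spatial orbit away from an exceptional set by means of resonant frequencies is taken from \cite{DLVY21}. The nondegeneracy of the finite-gap frequency map is due to Krichever and to Bikbaev and Kuksin (see \cite{BK93} and \cite[Sect.~4]{DLVY21}); we need a quantitative version of it.

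Section \ref{s2} treats Weyl--Titchmarsh functions along the flow \eqref{AL}, classifies the spectra of time-periodic solutions, and reduces our construction for \eqref{AL} to that for \eqref{Toda}. Section \ref{s3} contains estimates on isospectral tori with many gaps. The inductive step occupies Section \ref{s4}, and Section \ref{s5} passes to the limit. The classical facts we use are collected in Appendix \ref{A}.

To state the results, let $\Gamma$ and $\cM$ be subgroups of $\R$, and let $x$ denote the space variable, in $\Z$ or $\R$. A function is called \emph{$(\Gamma,\cM)$-almost periodic} if it is a uniform limit of linear combinations of the exponentials $e^{i(2\pi\gamma x+\nu t)}$, $\gamma\in\Gamma$, $\nu\in\cM$. Functions of $x$ alone are called \emph{$\Gamma$-almost periodic} in the analogous case.

\begin{theorem}\label{t1.1}
Let $\Gamma$ and $\cM$ be dense subgroups of $\R$, with $1/4\in\Gamma$ in the case of \eqref{AL}. Each of the equations \eqref{AL}--\eqref{KdV} has two bounded global solutions $f$ and $\wti f$ with the following properties.

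$(i)$ $f(\cdot,t)$ and $\wti f(\cdot,t)$ are $\Gamma$-almost periodic for every $t$.

$(ii)$ The Lax operators of $f(\cdot,0)$ and $\wti f(\cdot,0)$ are unitarily equivalent and have the same density of states. They are reflectionless and have purely absolutely continuous spectrum of multiplicity two.

$(iii)$ $f$ is $(\Gamma,\cM)$-almost periodic.

$(iv)$ For some $x$, the function $\wti f(x,\cdot)$ is not almost periodic.

\noindent For \eqref{AL} the initial data satisfy $\sup_k|\alpha_k|<1$, and for \eqref{Toda} they satisfy $\inf_na_n>0$. For \eqref{KdV} both solutions are bounded and analytic in $x$ in a fixed strip.
\end{theorem}

The choice $\Gamma=\mathbb Q$ gives limit-periodic data. The choice $\Gamma=\frac14\Z+\omega\Z$, with any irrational $\omega$, gives quasi-periodic data, and if $\cM$ has rank two as well, then $f$ is quasi-periodic in space and time.

\begin{theorem}\label{t1.2}
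For \eqref{AL} and \eqref{Toda}, Theorem \ref{t1.1} also holds with $(ii)$ replaced by the following: the two Lax operators have the same density of states and the same spectrum, which is purely singular continuous and has Hausdorff dimension zero. For \eqref{Toda} and $\Gamma=\mathbb Q$, the initial data in either version can be chosen arbitrarily close in norm to any given limit-periodic Jacobi matrix.
\end{theorem}

A subgroup of $\R$ which is not dense is cyclic. For such $\cM$ the solutions in $(iii)$ are periodic in time, and these are rigid. Here $M_\pm(z,k)$ denote the half-lattice Weyl--Titchmarsh functions of \cite{GZ06}, and no assumption is made on the dependence of $\alpha_k$ on $k$.

\begin{theorem}\label{t1.3}
Let $\alpha$ be a $\D$-valued solution of \eqref{AL} such that
\begin{equation}\label{per}
\alpha_{k+p}(t+T)=e^{i\varphi}\alpha_k(t),\qquad k\in\Z,\ t\in\R,
\end{equation}
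for some $p\in\Z$, $\varphi\in\R$, and $T\neq0$. Then $M_++M_-$ and $M_+M_-$ are rational functions of $z$. The operator $U$ is reflectionless on finitely many arcs, which form its absolutely continuous spectrum, and its singular spectrum is finite.
\end{theorem}

\section{Weyl--Titchmarsh Functions Along the Ablowitz--Ladik Flow}\label{s2}

Put $\Phi_\pm=(M_\pm-1)/(M_\pm+1)$. We recall from \cite[Sect.~2]{GZ06} that $M_+$ and $-M_-$ are Caratheodory functions, that $\Phi_+(0,k)=0$, and that $M_\pm(z,k)=-\ol{M_\pm(1/\ol z,k)}$. Given a $\D$-valued solution of \eqref{AL}, define
\begin{gather*}
T_k=\frac1{\rho_k}\begin{pmatrix}z^{1/2}&\alpha_kz^{-1/2}\\ \ol{\alpha_k}z^{1/2}&z^{-1/2}\end{pmatrix},\qquad
P_k=i\begin{pmatrix}d_k&\alpha_{k+1}-\alpha_kz^{-1}\\ \ol{\alpha_k}z-\ol{\alpha_{k+1}}&-d_k\end{pmatrix},\\
d_k=\tfrac12(z+z^{-1})-\Re(\alpha_{k+1}\ol{\alpha_k}).
\end{gather*}

\begin{lemma}\label{l2.1}
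Let $z\notin\partial\D\cup\{0\}$. The equations $Y_k=T_kY_{k-1}$ and $\dot Y_k=P_kY_k$ for $Y=(y_1,y_2)^\top$ are compatible. If $y_2/y_1=\Phi_+$ $($resp., $\Phi_-)$ at one point $(k,t)$, then this holds at all points.
\end{lemma}

\begin{proof}
Multiplying out shows that \eqref{AL} implies $\dot T_k=P_kT_k-T_kP_{k-1}$ (cf.\ \cite[Ch.~3]{GHMT08}). The vector which equals $(y_2,y_1)^\top$ for even $k$ and $(z^{1/2}y_1,z^{-1/2}y_2)^\top$ for odd $k$ satisfies the transfer matrix recursion of \cite[Sect.~2]{GZ06}. Hence $y_2/y_1=\Phi_\pm$ if and only if $Y$ is square summable at $\pm\infty$. This property is preserved in time, since $P_k$ is bounded uniformly in $k$ and $t$.
\end{proof}

The next argument adapts the classical use of a monodromy matrix to produce a spectral curve of finite genus (cf.\ \cite{Hi90}, \cite{No74}).

\begin{proof}[Proof of Theorem \ref{t1.3}]
Let $\mathsf M(z)$ be the propagator of the system in Lemma \ref{l2.1} from $(0,0)$ to $(p,T)$, followed by $\operatorname{diag}(e^{-i\varphi/2},e^{i\varphi/2})$. It has determinant one and is analytic in $\C\backslash\{0\}$ up to an overall sign. By \eqref{per} and Lemma \ref{l2.1}, it fixes both lines $y_2/y_1=\Phi_\pm(z,0)$.

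Since $|\Phi_+(z,k)|\le|z|$, the solution belonging to $\Phi_+$ satisfies
\[
\dot y_1/y_1=i/(2z)+O(1),\qquad |y_1(k)/y_1(k-1)|\asymp|z|^{1/2},\qquad z\to0 .
\]
As $T\ne0$, the corresponding eigenvalue of $\mathsf M(z)$ is unbounded near $z=0$. Thus $\mathsf M$ is not identically scalar.

Write $\mathsf M=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ in the coordinates $(y_1+y_2,y_1-y_2)$. Then $M_+$ and $M_-$ are distinct roots of $CM^2+(D-A)M-B=0$. Hence $C\not\equiv0$, and
\[
M_++M_-=(A-D)/C,\qquad M_+M_-=-B/C,\qquad z\notin\partial\D\cup\{0\}.
\]
The right-hand sides are meromorphic in $\C\backslash\{0\}$, and the left-hand sides are analytic at $0$ and $\infty$. So both are rational.

On $\partial\D$ the rational function $r=(M_+-M_-)^2$ is real and $M_++M_-$ is purely imaginary. Remove from $\partial\D$ the zeros and poles of $r$ and the poles of $M_++M_-$. On each remaining arc, $M_\pm$ have analytic boundary values. If $r>0$ there, then $M_+=-\ol{M_-}$ and $\Re M_+>0$. If $r<0$, then $M_\pm$ are purely imaginary and distinct. Up to additive constants and constant factors, the entries of the $2\times2$ Weyl--Titchmarsh matrix $\wti{\mathcal M}$ of $U$ are $1$, $M_++M_-$, and $M_+M_-$, each divided by $M_+-M_-$ \cite[Sect.~3]{GZ06}. Therefore the spectral measure is absolutely continuous and nonzero on arcs of the first kind, and vanishes on those of the second kind.
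\end{proof}

\begin{corollary}
If \eqref{per} holds and $\alpha_k(0)\to0$ as $k\to\infty$, then $\alpha=0$.
\end{corollary}

\begin{proof}
The essential spectrum is $\partial\D$, so $U$ is reflectionless on all of $\partial\D$. Now apply the Borg-type theorem \cite[Theorem~1.1]{GZ06}.
\end{proof}

We turn to the passage from Jacobi to CMV operators. It is a full-lattice version of the Geronimus relations (cf.\ \cite[Sect.~13.1]{Si05}, and \cite{Go06} for their compatibility with the flows).

\begin{lemma}\label{l2.3}
Let $J(t)$ solve \eqref{Toda}, where $J(0)$ is almost periodic, $\inf_na_n(0)>0$, and $\sigma(J(0))\subset(-2,2)$. Then there is a real sequence $\beta_k(t)\in(-1,1)$, with $\sup_k|\beta_k(0)|<1$, such that $\alpha_k=(-i)^k\beta_k$ solves \eqref{AL} and the following holds.

$(i)$ The pair $(\beta_{2n-1},\beta_{2n})$ is a fixed norm-continuous function of the $n$-th shift of $J(t)$. Conversely, $a_n^2$ and $b_n$ are polynomials in finitely many $\beta_k$.

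$(ii)$ Up to a fixed rotation, $U$ is unitarily equivalent to $e^{i\Theta}\oplus e^{-i\Theta}$, where $\Theta=\arccos(J/2)$. The density of states of $U$ is determined by that of $J$.
\end{lemma}

\begin{proof}
Let $J_n$ be the restriction of $J$ to $\ell^2((-\infty,n])$, and put
\[
1/p_n=(\delta_n,(2-J_n)^{-1}\delta_n),\qquad 1/q_n=(\delta_n,(2+J_n)^{-1}\delta_n).
\]
These numbers are bounded above and below by positive constants. They satisfy $p_{n+1}=2-b_{n+1}-a_n^2/p_n$ and $q_{n+1}=2+b_{n+1}-a_n^2/q_n$. In particular, $p_n+q_n<4$, uniformly at $t=0$. So we can define $\beta_k\in(-1,1)$ by
\[
p_n=(1-\beta_{2n-1})(1-\beta_{2n}),\qquad q_n=(1-\beta_{2n-1})(1+\beta_{2n}).
\]
With $v_k=(1-\beta_{k-1})(1+\beta_k)$, the two recursions give
\begin{equation}\label{Ger}
a_n^2=v_{2n}v_{2n+1},\qquad b_n+2=v_{2n-1}+v_{2n}.
\end{equation}
This proves $(i)$.

The numbers $p_n$ and $-q_n$ equal $a_n\psi_{n+1}/\psi_n$ for the Weyl solutions at $-\infty$ with energies $2$ and $-2$. These solutions evolve by $\dot\psi_n=\frac12(a_n\psi_{n+1}-a_{n-1}\psi_{n-1})$, so
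\[
\frac{\dot p_n}{p_n}=\frac{a_{n-1}^2}{p_{n-1}}-\frac{a_n^2}{p_n},\qquad
\frac{\dot q_n}{q_n}=\frac{a_n^2}{q_n}-\frac{a_{n-1}^2}{q_{n-1}}.
\]
Inserting $a_n^2/p_n=(1+\beta_{2n})(1+\beta_{2n+1})$ and $a_n^2/q_n=v_{2n+1}$ turns these equations into $\dot\beta_k=(1-\beta_k^2)(\beta_{k+1}-\beta_{k-1})$. This is \eqref{AL} for $\alpha$.

The factor $(-i)^k$ only rotates the CMV operator, up to conjugation by a diagonal unitary operator. So let $U=V_eV_o$ be the CMV operator of $\beta$. Here $V_e$ and $V_o$ are the direct sums, over even and odd $k$, of the reflections $\left(\begin{smallmatrix}-\beta_k&\rho_k\\ \rho_k&\beta_k\end{smallmatrix}\right)$ acting on the sites $k-1,k$. Their unit eigenvectors $e_k$ for the eigenvalue $-1$ satisfy $(e_{k-1},e_k)=-\frac12v_k^{1/2}$.

The operator $X=U+U^{-1}$ commutes with $V_o$. On $\ker(V_o+1)$ it is the compression of $2(1-V_e)-2$, which by \eqref{Ger} equals $J$ in the basis $\{e_{2n-1}\}$. Since $V_oUV_o=U^{-1}$, the involution $V_o$ interchanges the spectral subspaces of $U$ for the open upper and lower half circles. Thus $U\cong e^{i\Theta}\oplus e^{-i\Theta}$ on $\ker(U^2-1)^\perp$. The points $\pm1$ could only be isolated eigenvalues of finite multiplicity, and almost periodicity excludes these.

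Finally, $V_oU^m$ is conjugate to $V_e$ or $V_o$ by a banded unitary operator, so its trace per site vanishes. Hence $X$ and $J$ have the same density of states. That of $U$ is symmetric under complex conjugation and is therefore determined.
\end{proof}

\section{Estimates on Isospectral Tori}\label{s3}

From now on we treat the Toda case (T) and the KdV case (K) together. We write $H$ for the Jacobi or Schr\"odinger operator and $\|H-H'\|$ for the supremum distance between the coefficients. The diagonal Green's function at the origin is denoted by $F(H,z)=(H-z)^{-1}(0,0)$. We put $\kappa=\sqrt{-z}$ and $\T=\R/2\pi\Z$, and vectors carry the maximum norm.

\begin{hypothesis}\label{h3.1}
The set $E\subset\R$ is a finite union of nondegenerate closed intervals $($bands\,$)$, with $g\ge1$ gaps $\sG_j=(e_j^-,e_j^+)$ numbered from left to right. All finite endpoints lie in $(-2,2)$. In case {\rm(T)}, $E$ is compact, and in case {\rm(K)}, $E\supset[2,\infty)$. Moreover, $E$ is positioned so that the function $W$ below has the stated error term.
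\end{hypothesis}

Let $W$ and $\Omega$ be the functions which are analytic in $\C_+$ and real to the left of $E$, whose real parts are harmonic in $\C\backslash E$ and vanish on $E$, and which satisfy, as $z\to\infty$,
\[
\begin{array}{lll}
\text{(T)}&W=\log(-z/a_*)+O(z^{-2}),&\Omega=z+O(z^{-1}),\\[1mm]
\text{(K)}&W=\kappa+O(\kappa^{-3}),&\Omega=-8\kappa^3+O(\kappa^{-1}).
\end{array}
\]
The capacity $a_*$ stays fixed throughout, and constants may depend on it. Put $G=\Re W$. On $\R$ one has $\Im W=-\pi N$, where $N$ is the integrated density of states. We define the frequencies $N_j$ and $\nu_j$ by
\[
\Im W=-\pi N_j,\qquad \Im\Omega=-\nu_j\qquad\text{on }\sG_j .
\]
On $\sG_j$ the function $G$ is concave, with $G''(\lambda)=-\int(\lambda-y)^{-2}dN(y)$. Its maximum $h_j=G(c_j)$ is called the \emph{height} of the gap. The pairs $(N_j,h_j)$ can be prescribed freely and determine $E$ (Theorem \ref{tA.1}).

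Let $\omega_m(z)$ be the harmonic measure at $z\in\C\backslash E$ of the part of $E$ to the right of $\sG_m$. For $\mu\in\ol{\sG_j}$ put $\widehat\omega_m(\mu)=\omega_m(\mu)-\omega_m(e_j^+)$. The reflectionless operators with spectrum $E$ form a torus $\cT(E)$. It is parametrized by the Dirichlet data $(\mu_j,\sigma_j)\in\ol{\sG_j}\times\{\pm1\}$, where the sign is disregarded at the endpoints. Define
\begin{equation}\label{Abel}
\theta_m=\pi\sum_j\sigma_j\widehat\omega_m(\mu_j)\pmod{2\pi},\qquad S=\sum_j\sigma_jG(\mu_j).
\end{equation}
The phases $\theta\in\T^g$ are global coordinates on $\cT(E)$, and we regard $S$ as a function of $\theta$. Let $V(\theta)$ denote the coefficients at the origin, that is, $(a_0,b_0)$ or $u(0)$. By Lemma \ref{lA.3}, the solution with initial phases $\theta$ is
\begin{equation}\label{lin}
(x,t)\mapsto V(\theta+2\pi xN+t\nu),\qquad N=(N_j),\quad\nu=(\nu_j),
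\end{equation}
and for $0<\tau\le1$,
\begin{equation}\label{rec}
\begin{aligned}
\text{(T)}\quad&2\log(a_0/a_*)=S(\theta)-S(\theta+2\pi N),\\
&b_0=\tau^{-1}[S(\theta)-S(\theta+\tau\nu)]+O(\tau),\\
\text{(K)}\quad&u(0)=2\tau^{-1}[S(\theta+2\pi\tau N)-S(\theta)]+O(\tau),
\end{aligned}
\end{equation}
with absolute constants. Thus an error $\eta\le1$ in these values of $S$ causes an error $O(\eta/\tau+\tau)$ in $V$.

For $0<w\le1/2$, call $E$ \emph{$w$-regular} if all band lengths, all heights, and the distances of the endpoints to $\pm2$ are at least $w$. Then $g\le4/w$. In this section, $A\preceq B$ means $A\le Cw^{-C}B$ with $C$ independent of $E$ and $w$.

\begin{lemma}\label{l3.2}
Assume Hypothesis \ref{h3.1} and let $E$ be $w$-regular. Then $\dist(c_j,E)\ge cw^3$ and $|\nu|\preceq1$. The functions $G$ and $\omega_m$ are H\"older continuous of order $1/2$ on $[-2,2]$, with constants $\preceq1$. Moreover,
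\begin{equation}\label{Hol}
|S(\theta)-S(\theta')|\preceq|\theta-\theta'|,\qquad |V(\theta)-V(\theta')|\preceq|\theta-\theta'|^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Both $G$ and $|\Re\Omega|$ are bounded on $|z|\le4$ by a constant independent of $E$. In case (T) this follows from $G\le\log(6/a_*)$ and $|\Re(\Omega-z)|\le2$. In case (K) it follows from the maximum principle, by comparison with the corresponding functions of the set $[2,\infty)$.

Every $y\in E$ is an endpoint of an interval of length $w/2$ in $E$. The harmonic measure estimate for a slit disk gives $G(z)\le C(|z-y|/w)^{1/2}$ for $|y|,|z|\le3$. Since $h_j\ge w$, we get $\dist(c_j,E)\ge cw^3$. So the gaps have length at least $cw^3$, and likewise $|\omega_m(z)-\omega_m(y)|\preceq|z-y|^{1/2}$. Interior gradient estimates now give the H\"older continuity. They also give $|\nu_j|\preceq1$, by integrating $\Omega'$ from $-3$ to $c_j$ along a path at distance at least $cw^3$ from $E$.

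Let $Q$ be the monic polynomial vanishing at the endpoints of $E$. Let $\mathcal H$ be the $g$-dimensional space of functions $p/\sqrt Q$ with $\deg p<g$. It has the basis $\omega_m'$, and $\int_{\sG_j}\omega_m'=\delta_{j,m}$. The function $F(H,z)$ is a constant multiple of $\prod_j(z-\mu_j)/\sqrt{Q(z)}$, and $W'+F\in\mathcal H$ because the leading terms cancel. Hence
\[
W'+F=\sum_m\Big(\int_{\sG_m}F\Big)\omega_m' .
\]
Evaluating at the zeros $\mu_j$ of $F$ and differentiating \eqref{Abel}, we find $\partial S/\partial\theta_m=\pi^{-1}\int_{\sG_m}F$. For $\lambda\in\sG_m$ the product over the gaps to the right telescopes,
\[
\prod_{j>m}\frac{\mu_j-\lambda}{[(e_j^--\lambda)(e_j^+-\lambda)]^{1/2}}\le\prod_{j>m}\Big(\frac{e_j^+-\lambda}{e_j^--\lambda}\Big)^{1/2}\le(4/w)^{1/2},
\]
and the same holds on the left. Therefore $|F(\lambda)|\preceq[(\lambda-e_m^-)(e_m^+-\lambda)]^{-1/2}$, which proves the first bound in \eqref{Hol}. The second follows from \eqref{rec} with $\tau=\min(1,|\theta-\theta'|^{1/2})$.
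\end{proof}

\begin{lemma}\label{l3.3}
Assume Hypothesis \ref{h3.1}.

$(i)$ For fixed $N$, the map $(h_j)\mapsto\nu$ is a local diffeomorphism.

$(ii)$ There are constants $c,C>0$ with the following property. If $E$ is $w$-regular and $\xi\in\R^g$, $|\xi|\le cw^C$, then there is a $w/2$-regular set $E^1$ satisfying Hypothesis \ref{h3.1}, with $N^1=N$ and $\nu^1=\nu+\xi$. Corresponding endpoints of $E$ and $E^1$ differ by $\preceq|\xi|$, and
\begin{equation}\label{stab}
\sup_\theta|V^1(\theta)-V(\theta)|\preceq|\xi|^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Put $B_l(z)=W'(z)/(z-c_l)\in\mathcal H$ and $A_{j,l}=\int_{\sG_j}B_l$. Integration by parts gives $A_{j,l}=\int_{\sG_j}G(\lambda)(\lambda-c_l)^{-2}d\lambda>0$ for $j\neq l$, while $D_l=-A_{l,l}>0$. By Cauchy's theorem $\int_\R B_l(\lambda+i0)\,d\lambda=0$. Taking real parts,
\begin{equation}\label{dom}
D_l-\sum_{j\ne l}A_{j,l}=\int\frac{G(\lambda)\,d\lambda}{(\lambda-c_l)^2}>0,
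\end{equation}
where the integral is over the unbounded components of $\R\backslash E$. By a Neumann series, $-A$ has an inverse with nonnegative entries.

The quotient $\Omega'/W'$ is rational,
\[
\frac{\Omega'(z)}{W'(z)}=c_*z+\text{const}-\sum_l\frac{r_l}{z-c_l},\qquad c_*=1\ \text{in (T)},\quad c_*=24\ \text{in (K)}.
\]
The conditions $\int_{\sG_j}\Omega'=0$ read $(-Ar)_j=c_*\int_{\sG_j}G$. Consequently $r_j\ge0$ for all $j$, and then
\begin{equation}\label{res}
D_jr_j\ge\int_{\sG_j}G\ge\tfrac12h_j|\sG_j|,\qquad \Omega'(c_j)=-r_jG''(c_j).
\end{equation}

Fix $l$ and move every finite endpoint $e$ with velocity $1/(e-c_l)$. A dot now denotes the derivative along this deformation at fixed $z$. Near $e$, the function $W$ is a constant plus $(z-e)^{1/2}$ times an analytic function, so $\dot W+B_l$ is bounded. Its real part is a bounded harmonic function in $\C\backslash E$ which vanishes on $E$. Hence $\dot W=-B_l$. So $a_*$, the normalization of $W$, and $N$ are preserved, and $\dot h_j=-G''(c_l)\delta_{j,l}$.

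The same reasoning applies to $\dot\Omega+\Omega'/(z-c_l)$, except that this function has a pole at $c_l$. With $L_\mu$ as in \eqref{L}, it equals $\Omega'(c_l)\,\partial_\mu L_\mu|_{\mu=c_l}$. Taking imaginary parts in $\sG_m$ gives $\dot\nu_m=-\pi\Omega'(c_l)\omega_m'(c_l)$.

Now use the velocities $\dot e=\sum_ly_l/(e-c_l)$. We have $\sum_mA_{m,j}\omega_m'=B_j$, because both sides lie in $\mathcal H$ and have the same integrals over the gaps. Since $B_j(c_l)=G''(c_j)\delta_{j,l}$, we obtain
\begin{equation}\label{inv}
\sum_mA_{m,j}\dot\nu_m=\pi r_jG''(c_j)^2\,y_j,\qquad \dot h_j=-G''(c_j)\,y_j .
\end{equation}
As $A$ is invertible and $r_j>0$, this proves $(i)$.

For $(ii)$, define $y$ by \eqref{inv} with $\dot\nu=\xi$. This gives a smooth vector field on the space of endpoints. We have $|G''(c_j)|\ge c$, since $dN$ gives mass at least $c$ to $[-2,3]$. (In case (K), $dN$ dominates on $[2,3]$ the corresponding measure of $[-2,\infty)$.) Within distance $\frac12\dist(c_j,E)$ of $c_j$ one has $|G''|\preceq1$, and $\int_{\sG_j}|G'|=2h_j$. Hence $D_j\preceq1$. By \eqref{dom} and \eqref{res},
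\[
|y|+|\dot e|+|\dot h_j|\preceq|\xi|
\]
as long as the set is $w/2$-regular. So for $|\xi|\le cw^C$ the flow exists up to time one, and we let $E^1$ be the resulting set.

By Lemma \ref{l3.2}, the functions $G^1-G$ and $\omega_m^1-\omega_m$ are $\preceq|\xi|^{1/2}$ on $E\cup E^1$. By the maximum principle they are so everywhere. Transport Dirichlet data from $E$ to $E^1$ by affine maps of the gaps. The values of $\theta$ and $S$ in \eqref{Abel} then change by $\preceq|\xi|^{1/2}$. By \eqref{Hol}, $\sup_\theta|S^1(\theta)-S(\theta)|\preceq|\xi|^{1/2}$. Now \eqref{rec} with $\tau=|\xi|^{1/4}$ yields \eqref{stab}.
\end{proof}

\section{Opening Many Small Gaps}\label{s4}

Fix dense subgroups $\Gamma$ and $\cM$ of $\R$. A set satisfying Hypothesis \ref{h3.1} is called \emph{admissible} if $N_j\in\Gamma$ and $\nu_j\in\cM$ for all $j$.

\begin{hypothesis}\label{h4.1}
The set $E$ is admissible, and $\cI$ is a nondegenerate closed interval, with $\cI\subset[0,1]$ in case {\rm(T)} and $\cI\subset[0,N_g]$ in case {\rm(K)}.
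\end{hypothesis}

In this section $q\to\infty$, and constants may depend on $E$ and $\cI$ but not on $q$. Choose $\gamma\in\Gamma\cap[1/q,2/q]$ and put $h=q^{-3/4}$. We keep the $g$ \emph{old} gaps with their frequencies $N_j$. We add \emph{new} gaps of height $h$ whose frequencies are those multiples of $\gamma$ in $\cI$ that have distance at least $\gamma/2$ from $0$, $1$, and the old $N_j$. Their number $n$ is comparable to $q$. The resulting set is denoted by $E^0$, and its data carry the superscript $0$.

\begin{lemma}\label{l4.2}
Assume Hypothesis \ref{h4.1}. For large $q$, the heights of the old gaps can be chosen so that the following holds.

$(i)$ $\nu_m^0=\nu_m$ for every old gap. The outer endpoints and the endpoints of the old gaps converge to those of $E$. Moreover, $G^0\to G$ and, for old $m$, $\omega_m^0\to\omega_m$, uniformly on $[-2,2]$.

$(ii)$ If $m$ is old and $\mu$ lies in a new gap, then $cG^0(\mu)\le|\widehat\omega_m^0(\mu)|\le CG^0(\mu)$.

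$(iii)$ $E^0$ is $w$-regular with $w=\exp(-Cq^{1/4})$.

$(iv)$ In case {\rm(T)} with $\cI=[0,1]$, all bands have length at most $C\exp(-cq^{1/4})$.
\end{lemma}

\begin{proof}
First let the old heights be any vectors converging to those of $E$. By the Caratheodory kernel theorem, $W^0\to W$ locally uniformly in $\C_+$. Hence the distribution functions $N^0(\lambda)$ converge to $N(\lambda)$, and $G^0\to G$ in $L^1_{\rm loc}(\R)$.

Let $K$ be $E^0$ with its new gaps filled in, so that $G^0\le h$ on $K$. The convergence of $N^0(\lambda)$ shows that every compact interval inside a band of $E$ eventually lies in the corresponding component of $K$. These components cannot extend a fixed distance beyond the bands, because $G>0$ off $E$. So the endpoints of $K$ converge to those of $E$. The maximum principle gives $G_K\le G^0\le G_K+h$, and thus $G^0\to G$ uniformly on compact sets.

Surround each bounded band of $E$ by a fixed Jordan curve enclosing no other band. All new gaps lie inside these curves. On the curves $G^0$ is bounded above and below, while $\omega_m^0$ and $\Re\Omega^0$ are bounded (see the proof of Lemma \ref{l3.2}). Inside each curve, $\omega_m^0$ is identically $0$ or identically $1$ on $E^0$. The maximum principle gives
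\[
|\widehat\omega_m^0|+|\Re\Omega^0|\le CG^0\le Ch\quad\text{on the new gaps}.
\]
Hence $\omega_m^0$ and $\Re\Omega^0$ differ by $O(h)$ from the corresponding functions of $K$, and so they converge to $\omega_m$ and $\Re\Omega$. It follows that $\nu_m^0\to\nu_m$ for old $m$. It also follows that $\omega_m^0$ and $1-\omega_m^0$ are bounded below on the curves, and the maximum principle gives the lower bound in $(ii)$.

The same argument applies to any limiting heights near those of $E$. So the continuous map from old heights to old time frequencies converges, uniformly near the heights of $E$, to the local diffeomorphism of Lemma \ref{l3.3}\,$(i)$. By Brouwer degree we can choose old heights, converging to those of $E$, for which $\nu_m^0=\nu_m$ exactly. This proves $(i)$ and $(ii)$.

A bounded band $I$ of $E^0$ has $dN^0$-measure at least $\gamma/2$. For $\lambda\in I$,
\[
\frac\gamma2\log\frac{h^2}{|I|}\le\frac12\int\log\Big(1+\frac{h^4}{(\lambda-y)^2}\Big)dN^0(y)=G^0(\lambda+ih^2)\le G_K(\lambda+ih^2)+h\le Ch .
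\]
Hence $|I|\ge h^2e^{-Ch/\gamma}$, which is $(iii)$.

In the situation of $(iv)$, the conformal map $iW^0$ sends each band to the bottom of a channel of width at most $2\pi\gamma$ and depth at least $h$. The harmonic measure of the band in $\C_+$, seen from $z=i$, is therefore at most $Ce^{-h/(2\gamma)}$. This harmonic measure is comparable to the length of the band.
\end{proof}

We write the phases of $\cT(E^0)$ as $(\theta,\phi)\in\T^g\times\T^n$, with $\theta$ old and $\phi$ new. The next two lemmas show that $\phi$ is almost always irrelevant, but not always.

\begin{lemma}\label{l4.3}
Assume Hypothesis \ref{h4.1} and let $\eps>0$. There is $c>0$ such that, for large $q$, the set where $|V^0(\theta,\phi)-V(\theta)|>\eps$ has Haar measure at most $\exp(-cq^{1/2})$.
\end{lemma}

\begin{proof}
The Jacobian of the map from Dirichlet data to phases has modulus proportional to $|\det((\omega_m^0)'(\mu_j))|$, which does not depend on the signs. So under Haar measure, given all $\mu_j$, the signs $\sigma_j$ are independent and uniform. Consider the $g+1$ sums over the new gaps
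\[
\sum_{j\ \new}\sigma_jG^0(\mu_j),\qquad \sum_{j\ \new}\sigma_j\widehat\omega_m^0(\mu_j),\quad m\text{ old}.
\]
By Lemma \ref{l4.2}\,$(ii)$ their terms are $O(h)$, and $nh^2=O(q^{-1/2})$. By Hoeffding's inequality, all of them are at most $\eta$ in modulus outside a set of measure $2(g+1)\exp(-c\eta^2q^{1/2})$.

Off this set, transport the old Dirichlet data affinely to the gaps of $E$. By Lemma \ref{l4.2}\,$(i)$, the resulting point of $\cT(E)$ has phases within $\pi\eta+o(1)$ of $\theta$, and its value of $S$ is within $\eta+o(1)$ of $S^0(\theta,\phi)$. By \eqref{Hol} for the fixed set $E$,
\begin{equation}\label{SS}
|S^0(\theta,\phi)-S(\theta)|\le C\eta+o(1).
\end{equation}
The formulas \eqref{rec} involve at most three translates of $(\theta,\phi)$. The old components of these translations are the same for $E^0$ and $E$, and Haar measure is translation invariant. So outside a set of at most three times the above measure, \eqref{SS} holds at all of these points, and $|V^0-V|\le C(\eta/\tau+\tau)+o(1)$. Now choose $\tau$ and then $\eta$ small.
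\end{proof}

\begin{lemma}\label{l4.4}
Assume Hypothesis \ref{h4.1} and fix an old gap $m$. For large $q$, every $\theta\in\T^g$, and either endpoint $e$ of this gap of $E^0$, there is $\phi\in\T^n$ such that the operator with phases $(\theta,\phi)$ has $\mu_m=e$.
\end{lemma}

\begin{proof}
Fix $\mu_m=e$ and let the other old Dirichlet data range over their $(g-1)$-dimensional torus $X$. For each new $j$, let $\epsilon_j$ be the sign of $\widehat\omega_m^0(c_j^0)$. As $y$ runs through $[-1,1]$, move $(\mu_j,\sigma_j)$ continuously from $(c_j^0,-\epsilon_j)$ to $(c_j^0,\epsilon_j)$.

For $j\ne l$, the term $\sigma_j\widehat\omega_l^0(\mu_j)$ vanishes at both ends of the $j$-th gap, so it is a continuous real function of $(\mu_j,\sigma_j)$. For $j=l$, the corresponding term of $\theta_l$ winds once around $\T$. Thus \eqref{Abel} defines a continuous map
\[
X\times[-1,1]\to\T^{g-1}\times\R,
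\]
whose first component consists of the old phases other than $\theta_m$ and whose second is a lift of $\theta_m$. The first component has degree $\pm1$ on each slice $X\times\{y\}$. By Lemma \ref{l4.2}\,$(ii)$, the second is at least $cnh-\pi g$ for $y=1$ and at most $-cnh+\pi g$ for $y=-1$. Since $nh\to\infty$, degree theory shows that the image contains $\T^{g-1}\times[-\pi,\pi]$.
\end{proof}

We can now carry out the inductive step. The evolution of $H$ under \eqref{Toda} or \eqref{KdV} is denoted by $H(t)$.

\begin{theorem}\label{t4.5}
Assume Hypothesis \ref{h4.1}. Let $H,\wti H\in\cT(E)$, let $\lambda_0$ lie in a gap with $\dist(\lambda_0,E)>d>0$, and let $\eps,R>0$. Then there are an admissible set $E'$ with $\dist(\lambda_0,E')>d$, operators $H',\wti H'\in\cT(E')$, and a time $T>0$ with the following properties.

$(i)$ The frequencies $N_j'$ are the $N_j$ together with some points of $\cI$. In case {\rm(T)} with $\cI=[0,1]$, the bands $I$ of $E'$ satisfy $\sum|I|^\eps<\eps$.

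$(ii)$ $\|H'(t)-H(t)\|<\eps$ for all $t\in\R$.

$(iii)$ $\|\wti H'(t)-\wti H(t)\|<\eps$ and $\|\wti H'(t-T)-\wti H(t)\|<\eps$ for $|t|\le R$.

$(iv)$ $|F(\wti H'(T),\lambda_0)-F(\wti H,\lambda_0)|\ge c_0$, where $c_0>0$ depends only on $d$.
\end{theorem}

\begin{proof}
Let $\theta$ and $\wti\theta$ be the phases of $H$ and $\wti H$. Put $\eta=\eps/4$ and
\[
s=\exp(-q^{1/3}).
\]
By Lemma \ref{l4.2}\,$(iii)$, $w^{-C}s^{1/4}\to0$ for every $C$. Hence, by \eqref{Hol}, changing phases by $O(s)$ changes $V^0$ by $o(1)$. By Lemma \ref{l3.3}, the time frequencies of $E^0$ can be changed by $O(s)$ at the same cost. On the other hand, $s^{-C}\exp(-cq^{1/2})\to0$ for all $C,c>0$.

\emph{Step 1: Good phases.} The new spatial frequencies form a vector $\gamma\mathbf m$ with $\mathbf m\in\Z^n$ and $|\mathbf m|\le Cq$. Given $v\in\R^n$ and $L>0$, call $\phi\in\T^n$ \emph{$(v,L)$-good} if
\[
|V^0(\vartheta,\phi+y\mathbf m+tv)-V(\vartheta)|\le2\eta\quad\text{for all }\vartheta\in\T^g,\ y\in\T,\ |t|\le L.
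\]
Suppose $L|v|\le s^{-3}$. If $\phi$ is not good, then by \eqref{Hol} the left-hand side exceeds $\eta$ on a set of parameters $(\vartheta,y,t)$ of relative measure at least $s^{g+6}$. By Fubini's theorem and Lemma \ref{l4.3}, the set of such $\phi$ has measure at most
\[
s^{-g-6}\exp(-cq^{1/2})=o(1),
\]
uniformly in $v$ and $L$.

\emph{Step 2: The time $T$ and the exceptional point.} The almost periods of $t\mapsto t\nu\in\T^g$ are relatively dense. So for large $q$ there is $T\in[s^{-1},2s^{-1}]$ such that
\begin{equation}\label{ap}
\sup_\vartheta|V(\vartheta-T\nu)-V(\vartheta)|\le\eta .
\end{equation}

For any operator in $\cT(E^0)$, the function $F$ vanishes at the Dirichlet eigenvalue in the gap containing $\lambda_0$. Its derivative in that gap is the squared norm of the Green's kernel with one argument at the origin. This is bounded below by an absolute constant, because the coefficients are uniformly bounded. So if the Dirichlet eigenvalue is the left or the right endpoint, then $F(\cdot,\lambda_0)\ge cd$ or $F(\cdot,\lambda_0)\le-cd$, respectively. By Lemma \ref{l4.4} there is $\phi^*$ such that the operator $H^*\in\cT(E^0)$ with phases $(\wti\theta+T\nu,\phi^*)$ satisfies
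\begin{equation}\label{bad}
|F(H^*,\lambda_0)-F(\wti H,\lambda_0)|\ge cd .
\end{equation}

\emph{Step 3: The new frequencies.} The map $\phi\mapsto2\phi-\phi^*$ preserves Haar measure. By Step 1 there is $\wti\phi$ such that both $\wti\phi$ and $2\wti\phi-\phi^*$ are $(\nu^0_\new,R)$-good. Choose $\delta\in\cM\cap[s^2,2s^2]$. There is a vector $v\in\delta\Z^n$ with
\begin{equation}\label{aim}
|v-\nu_\new^0|\le2\pi/T+\delta=O(s),\qquad \wti\phi+Tv=\phi^*+O(s)\pmod{2\pi}.
\end{equation}
Indeed, solve the congruence exactly with an error of at most $2\pi/T$ in $v$, and round to $\delta\Z^n$, noting that $T\delta\le4s$.

Lemma \ref{l3.3} gives a set $E'$ with the spatial frequencies of $E^0$ and the time frequencies $(\nu,v)$. It is admissible, and $\sup|V'-V^0|=o(1)$. Its endpoints differ from those of $E^0$ by $o(w)$. So $\dist(\lambda_0,E')>d$, and $(i)$ follows from Lemma \ref{l4.2}\,$(iv)$.

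Only now do we choose the new phases of $H'$. Since $|v|\le Cw^{-C}$, we have $2\pi|v|/\delta\le s^{-3}$. By Step 1 there is a $(v,2\pi/\delta)$-good point $\phi$. Let $H'$ and $\wti H'$ be the operators in $\cT(E')$ with phases $(\theta,\phi)$ and $(\wti\theta,\wti\phi)$.

\emph{Step 4: Verification.} By \eqref{lin}, the coefficients of $H'(t)$ at the point $x$ are
\[
V'(\theta+2\pi xN+t\nu,\ \phi+2\pi x\gamma\mathbf m+tv).
\]
The map $t\mapsto tv\in\T^n$ has period $2\pi/\delta$. Since $\phi$ is good, $\|H'(t)-H(t)\|\le2\eta+o(1)$ for all $t$. This is $(ii)$.

For $|t|\le R$, \eqref{aim} gives
\[
\wti\phi+tv=\wti\phi+t\nu^0_\new+O(s),\qquad
\wti\phi+(t-T)v=2\wti\phi-\phi^*+t\nu^0_\new+O(s).
\]
Hence $\wti H'(t)$ and $\wti H'(t-T)$ are within $2\eta+o(1)$ of $\wti H(t)$ and $\wti H(t-T)$, respectively. Together with \eqref{ap}, this proves $(iii)$.

Finally, \eqref{aim} gives $\|\wti H'(T)-H^*\|=o(1)$. Since $\lambda_0$ has distance at least $d$ from both spectra, $(iv)$ follows from \eqref{bad}.
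\end{proof}

\section{Isospectral Pairs of Solutions}\label{s5}

\begin{proof}[Proof of Theorems \ref{t1.1} and \ref{t1.2}]
We first treat \eqref{Toda} and \eqref{KdV}.

\emph{Step 1: The limits.} Start with a set having one small gap and a small frequency $N_1\in\Gamma$, with $a_*=1/2$ in case (T). By Lemma \ref{l3.3} a small change makes it an admissible set $E_1$. Take $H_1=\wti H_1\in\cT(E_1)$, and fix $\lambda_0$ in the gap and $0<d<\dist(\lambda_0,E_1)$.

Apply Theorem \ref{t4.5} repeatedly, with parameters $\cI_k$, $\eps_k$, $R_k$, to obtain $E_{k+1}$, $H_{k+1}$, $\wti H_{k+1}$, and $T_k$. We take $R_{k+1}\ge R_k+T_k+1$. The sum $\eps_k^*=\sum_{l\ge k}\eps_l$ can be made smaller than any positive number chosen after $E_k$ is known. In case (T), we choose $\eps_1^*$ so small that all spectra stay in a compact subset of $(-2,2)$ and the $a_n(0)$ stay bounded below.

Then $H_k(t)\to H(t)$ in norm, uniformly in $t\in\R$, and $\wti H_k(t)\to\wti H(t)$ in norm, locally uniformly in $t$. The limits are solutions. In case (K) this uses the uniform bound in a strip from Theorem \ref{tA.2}, which the limits inherit. By \eqref{lin} and admissibility, items $(i)$ and $(iii)$ of Theorem \ref{t1.1} hold. Norm convergence shows that $H$ and $\wti H$ both have the spectrum $\Sigma=\lim E_k$ and the integrated density of states $N_\infty=\lim N_{E_k}$.

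\emph{Step 2: Failure of almost periodicity.} By Theorem \ref{t4.5}\,$(iii)$ and $(iv)$,
\begin{gather}
\sup_{|t|\le R_k}\|\wti H(t-T_k)-\wti H(t)\|\le2\eps_k^*\to0,\label{back}\\
\liminf_{k\to\infty}|F(\wti H(T_k),\lambda_0)-F(\wti H(0),\lambda_0)|\ge c_0 .\label{forw}
\end{gather}
Suppose that at every point $x$ each coefficient $f(t)$ of $\wti H(t)$ is almost periodic. The translates $f(\cdot-T_k)$ are precompact in the supremum norm, and by \eqref{back} they converge to $f$ pointwise. So they converge uniformly, and evaluating at $T_k$ gives $f(T_k)\to f(0)$. Thus the coefficients of $\wti H(T_k)$ converge boundedly and pointwise to those of $\wti H(0)$. Since $\dist(\lambda_0,\Sigma)\ge d$, the Green's functions at $\lambda_0$ converge. This contradicts \eqref{forw} and proves item $(iv)$.

\emph{Step 3: Absence of eigenvalues.} The product formula for $F$ shows that $y|F(\cdot,\lambda+iy)|\to0$ as $y\downarrow0$, uniformly on $\cT(E_k)$ and in $|\lambda|\le2$. Choose $y_k>0$ for which this quantity is less than $1/k$. Then take $\eps_k^*$ so small that it is less than $2/k$, at $y=y_k$, for all translates of $H$ and $\wti H$. The spectral measures representing the diagonal Green's functions of $H$ and $\wti H$ then have no atoms in $[-2,2]$. So neither operator has an eigenvalue there.

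\emph{Step 4: Absolutely continuous spectrum.} For Theorem \ref{t1.1}, take nested intervals $\cI_k$ shrinking to a point. Let $\mathcal N$ consist of this point, $0$, $1$, and all spatial frequencies which occur. It is closed and countable.

Suppose $N_\infty(\lambda)\notin\mathcal N$. Since $N_\infty$ is continuous and $N_{E_k}\to N_\infty$ locally uniformly, a fixed open interval $I\ni\lambda$ is contained in $E_k$ for all large $k$. The Weyl function $m_+$ of $H_k$ continues analytically through $I$ as $-\ol{m_-(\ol z)}$, and the continued function has values in $\C_+$. By Montel's theorem the same holds for $H$, and likewise for $\wti H$. So both operators are reflectionless on $I$, and their spectrum there is purely absolutely continuous of multiplicity two.

Since $\Sigma$ is the support of $dN_\infty$, each value of $N_\infty$ is taken at no more than two points of $\Sigma$. The remaining part of $\Sigma$ is therefore countable. In case (K) both operators are reflectionless on $(2,\infty)$ by the same argument, so by Step 3 this countable set carries no spectral measure. Thus $H$ and $\wti H$ are both unitarily equivalent to multiplication by $\lambda$ in $L^2(\Sigma;\C^2)$, which is item $(ii)$.

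\emph{Step 5: Singular spectrum.} For Theorem \ref{t1.2}, take $\cI_k=[0,1]$ for all $k$. By Theorem \ref{t4.5}\,$(i)$, if $\eps_{k+1}^*$ is small enough, then $\Sigma$ is covered by slightly enlarged bands $I$ of $E_{k+1}$ with $\sum|I|^{\eps_k}<2\eps_k$. So $\Sigma$ has Hausdorff dimension zero. By Step 3 the spectrum is purely singular continuous.

A limit-periodic Jacobi matrix can be approximated by a nonconstant periodic one. The latter lies in a torus $\cT(E)$ with rational $N_j$. Adding a constant to $b$ and rescaling $J(t)$ to $cJ(ct)$, which replaces $\cM$ by $c\cM$, we may assume Hypothesis \ref{h3.1}. Lemma \ref{l3.3} then gives an arbitrarily close matrix with admissible spectrum, and we start the induction there.

\emph{Step 6: CMV operators.} Apply the Toda case with the groups $2\Gamma$ and $\cM$, and then Lemma \ref{l2.3}. Since $1/4\in\Gamma$, part $(i)$ of that lemma transfers items $(i)$, $(iii)$, and $(iv)$ to \eqref{AL}. Part $(ii)$ transfers the spectral type, the multiplicity, the unitary equivalence, the Hausdorff dimension, and the equality of the densities of states. Finally, an almost periodic CMV operator is reflectionless on its absolutely continuous spectrum \cite{BRZ09}.
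\end{proof}

\begin{remark}
In the quasi-periodic case, the construction only shows that the sampling functions on the torus are continuous. It leaves open whether a spectral criterion exists among data with analytic sampling functions.
\end{remark}

\appendix
\section{Classical Facts on Finite-Gap Operators}\label{A}

We use the notation of Section \ref{s3}.

\begin{theorem}[\cite{EY12}, \cite{MO75}]\label{tA.1}
The function $iW$ maps $\C_+$ conformally onto the half-strip $\{0<\Re\zeta<\pi,\ \Im\zeta>0\}$ in case {\rm(T)}, and onto the first quadrant in case {\rm(K)}, with the slits $\pi N_j+i(0,h_j]$ removed. Every such slit domain arises from a unique finite-gap set for which $W$ has the expansion of Section \ref{s3}. This set depends continuously on the heights.
\end{theorem}

\begin{theorem}\label{tA.2}
$(i)$ {\rm(\cite[Ch.~1]{GH03}, \cite{SY95}, \cite{SY97}, \cite[Chs.~8, 9, 13]{Te00})} The Dirichlet data and the phases \eqref{Abel} each parametrize $\cT(E)$ homeomorphically. This torus is invariant under translations and under the time evolution. Let $\psi_\pm(z;x,t)$ be the Weyl solutions which satisfy the Lax equation and equal $1$ at $(0,0)$. They are meromorphic in $\C\backslash E$, real on $\R\backslash E$, and complex conjugate to each other on $E$. Moreover,
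\begin{equation}\label{prod}
\psi_+\psi_-=\prod_j\frac{z-\mu_j'}{z-\mu_j},
\end{equation}
where $(\mu_j,\sigma_j)$ and $(\mu_j',\sigma_j')$ are the Dirichlet data at $(0,0)$ and $(x,t)$. The pole $\mu_j$ belongs to $\psi_{\sigma_j}$ and the zero $\mu_j'$ to $\psi_{\sigma_j'}$.

$(ii)$ {\rm(\cite{Ma91})} Potentials with spectrum in $[-2,\infty)$ which are reflectionless on $(2,\infty)$ are analytic and uniformly bounded in a fixed strip around $\R$.
\end{theorem}

For $\mu$ in a gap, let $L_\mu$ be analytic in $\C_+$ and real to the left of $E$, with real part the Green's function of $\C\backslash E$ with pole $\mu$. The Riesz measure of this Green's function is the harmonic measure at $\mu$ minus the unit mass at $\mu$. Therefore
\begin{equation}\label{L}
\Im L_\mu=\pi\widehat\omega_m(\mu)\quad\text{near the left end of }\sG_m .
\end{equation}

\begin{lemma}\label{lA.3}
The formulas \eqref{lin} and \eqref{rec} hold.
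\end{lemma}

\begin{proof}
By continuity we may assume that all $\mu_j$ and $\mu_j'$ lie in the open gaps. Put $\Lambda=\psi_+/\psi_-$. The Lax equations are $\dot\psi_n=\frac12(a_n\psi_{n+1}-a_{n-1}\psi_{n-1})$ in case (T) and $\psi_t=2(u+2z)\psi_x-u_x\psi$ in case (K). As $z\to\infty$ they give
\[
\begin{array}{lll}
\text{(T)}&\dfrac{\Lambda(n+1)}{\Lambda(n)}=\dfrac{a_n^2}{z^2}\big(1+O(z^{-1})\big),&\partial_t\log\Lambda=-z+b_n+O(z^{-1}),\\[3mm]
\text{(K)}&\partial_x\log\Lambda=-2\kappa-u/\kappa+O(\kappa^{-3}),&\partial_t\log\Lambda=8\kappa^3+O(\kappa^{-1}).
\end{array}
\]
Also $|\Lambda|=1$ on $E$. Consequently,
\begin{equation}\label{BA}
\log\Lambda=-2xW-t\Omega+\sum_j\sigma_jL_{\mu_j}-\sum_j\sigma_j'L_{\mu_j'} .
\end{equation}
Indeed, the real part of the difference is a bounded harmonic function vanishing on $E$, and both sides are real to the left of $E$.

By \eqref{prod}, $\Lambda=\psi_+^2/(\psi_+\psi_-)$ is positive near the left end of each gap. Taking imaginary parts in \eqref{BA} and using \eqref{L}, we get $\theta'=\theta+2\pi xN+t\nu$. This is \eqref{lin}.

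Now let $z\to-\infty$. By the symmetry of the Green's function, $L_\mu(z)\to G(\mu)$ in case (T) and $\kappa L_\mu(z)\to2G(\mu)$ in case (K). Comparing coefficients in \eqref{BA} gives, in case (T),
\[
2\log(a_0/a_*)=S(\theta)-S(\theta+2\pi N),\qquad \int_0^tb_0=S(\theta)-S(\theta+t\nu),
\]
and in case (K),
\[
\int_0^xu=2[S(\theta+2\pi xN)-S(\theta)].
\]
Since $|\dot b_0|\le4$, and $u_x$ is bounded by Theorem \ref{tA.2}\,$(ii)$, \eqref{rec} follows.
\end{proof}

\end{document}
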